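\documentclass{amsproc}

\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[On the spectrum of a vector field]{On the spectrum and the index of a
vector field at an isolated singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}

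\subjclass{Primary 32S35, 57R25; Secondary 14P25, 32W05}

\begin{abstract}
A spectrum is attached to an isolated singular point of an arbitrary
holomorphic vector field. It consists of the rates of decay of a family of
$L^2$-norms on the local algebra. It depends only on this algebra, is
symmetric, and satisfies a Thom--Sebastiani formula. For a gradient field it
coincides with the set of spectral pairs of Steenbrink's mixed Hodge structure.
The multiplicity of its centre bounds the index of a real field. This extends
Arnold's Hodge-theoretic estimate of the index from gradient fields to all real
analytic vector fields with an algebraically isolated singular point.
\end{abstract}
\maketitle

\section*{Introduction}

There are two classical ways to compute the index of an algebraically isolated
singular point of a real analytic vector field $X$ on $\RR^n$. The first one
applies to every field: the index is the signature of the residue form on the
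local algebra $Q_X$ (\cite{EL}, \cite{Kh}). The second one uses vanishing cycles
and requires a potential, $X=\grad f$ (\cite{GZ}, \cite{V2}; see \cite{EG} for
gradient fields on complete intersections). The vanishing cohomology carries a
mixed Hodge structure \cite{St}, and for $n=2k$ Arnold \cite{A} proved the
inequality
$$|\ind_0\grad f|\le h^{k,k}_1 ,$$
where the right-hand side is a Hodge number for the eigenvalue $1$ of the
monodromy. For homogeneous $f$ this is the Petrovskii--Oleinik inequality. In the
same paper he showed that the Petrovskii--Oleinik bound also holds for
homogeneous fields which are not gradients. For these fields it is sharp
\cite{Kho}. This suggests that the Hodge numbers belong to the vector field
rather than to its potential. However, a general field has neither a grading nor
a Milnor lattice from which they could be read off.

We show that the numerical data of the mixed Hodge structure do extend to all
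vector fields. We define a family of norms $\|\cdot\|_\tau$ on $Q_X$ by a
minimisation problem for the operator $\db+\tau\sum X_i\,dz_i\wedge$. Its
singular values $\lambda_1(\tau)\ge\dots\ge\lambda_\mu(\tau)$, taken up to bounded
factors as $\tau\to\infty$, depend only on the algebra $Q_X$
(Section~\ref{sec1}). Let $h(X)$ be the number of those which have the order
$\tau^{-n/2}$. We prove that
$$|\ind_0X|\le h(X)$$
for every real field, and that for the gradient of any function with an isolated
critical point
$$\lambda_j(\tau)\asymp\tau^{-\alpha_j}(\log\tau)^{w_j/2},$$
where $(\alpha_j,w_j)$ are the spectral pairs (Theorem~\ref{theo1}). Thus $h(X)$
is Arnold's Hodge number for a gradient field. For a homogeneous field it is the
Petrovskii number. The main work is the computation for gradient fields, which
is prepared in Section~\ref{sec2}. The relation to earlier norm estimates in
Hodge theory, and a question which remains open, are discussed at the end.

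\section{Basic definitions}\label{sec1}

Let $X=(X_1,\dots,X_n)$ be a germ of a holomorphic vector field on $(\CC^n,0)$
with an isolated zero. Put $I_X=(X_1,\dots,X_n)$, $Q_X=\cO_{\CC^n,0}/I_X$,
$\mu=\mu(X)=\dim Q_X$, and $dz=dz_1\wedge\dots\wedge dz_n$. We denote by
$\Res_X(a)$ the Grothendieck residue of $a\,dz/X_1\cdots X_n$. The bilinear form
$\Res_X(ab)$ on $Q_X$ is non-degenerate \cite[Chap.~5, \S1]{GH}. Throughout,
$\tau$ is a large positive parameter. We write $x\lesssim y$ if $x$ is at most a
constant multiple of $y$, the constant being independent of $\tau$ and of the
vectors involved. We write $x\asymp y$ if $x\lesssim y\lesssim x$.

Let $B$ be a small open ball around the origin, and let
$$\omega=\sum X_i\,dz_i,\qquad D=D_\tau=\db+\tau\,\omega\wedge .$$
One has $D^2=0$, whether or not $\omega$ is closed. Let $\cL^k$ be the sheaf of
$k$-forms $\eta$ such that $\eta$ and $\db\eta$ are locally square integrable.
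These sheaves are fine. By the Dolbeault lemma, $(\cL^\bullet,D)$ is
quasi-isomorphic to the Koszul complex $(\Omega^\bullet,\tau\omega\wedge)$.
Therefore its cohomology on $B$, with or without compact supports, is $Q_X$ in
degree $n$ and zero in the other degrees. A $D$-closed $n$-form $\eta$ has the
class $[\eta]=a\in Q_X$ if $\eta-a\,dz$ is $D$-exact near the origin. Elements of
$Q_X$ will be represented by polynomials from a fixed complement of $I_X$.

We need a way to cut off closed forms. On $B\setminus\{0\}$ let $\sigma$ be the
contraction with $|X|^{-2}\sum\bar X_i\,\partial/\partial z_i$. Then
$D\sigma+\sigma D=\tau+\kappa$, where $\kappa=\db\sigma+\sigma\db$ is an operator
of order zero and of bidegree $(-1,1)$. The operator $\tau+\kappa$ commutes with
$D$ and $\sigma$. Hence
$$T=\sigma(\tau+\kappa)^{-1}=\sum_{k=0}^{n-1}(-1)^k\tau^{-k-1}\sigma\kappa^k$$
satisfies $DT+TD=1$. Fix a smooth function $\chi:B\to[0,1]$ with compact support,
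equal to $1$ near the origin, and put
$$K\eta=\chi\eta+\db\chi\wedge T\eta .$$
The operators $K=K_\tau$ are bounded in $L^2$ uniformly in $\tau\ge1$. If
$D\eta=0$, then $K\eta=\eta-D((1-\chi)T\eta)$ is a $D$-closed form with compact
support and with the same class as $\eta$.

Let $P$ be the operator which multiplies $(p,q)$-forms by $p$, and let
$\eta^\vee=(-1)^P\eta$. For a $k$-form $\xi$ one has
\begin{equation}\label{leib}
\db(\xi\wedge\eta^\vee)=D\xi\wedge\eta^\vee+(-1)^k\xi\wedge(D\eta)^\vee .
\end{equation}
For $D$-closed $n$-forms $\eta$ and $\eta_1$ it follows that
\begin{equation}\label{res}
\int_BK\eta\wedge\eta_1^\vee=c_n\tau^{-n}\Res_X([\eta][\eta_1]),
\end{equation}
where $c_n\ne0$ depends only on $n$. Indeed, by (\ref{leib}) and the Stokes
formula the integral depends only on the classes. For $\eta=a\,dz$ and
$\eta_1=b\,dz$ it equals
$\pm\tau^{-n}\int ab\,\db\chi\wedge\sigma\kappa^{n-1}(dz)\wedge dz$. Up to a
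constant, this is the Bochner--Martinelli representation of the residue
\cite[Chap.~5, \S1]{GH}.

\begin{definition}
For $a\in Q_X$ let
$$\|a\|_\tau=\inf\{\,\|\eta\|_{L^2(B)}:\ D_\tau\eta=0,\ [\eta]=a\,\}.$$
\end{definition}

By (\ref{res}) the map $\eta\mapsto[\eta]$ is continuous on the Hilbert space of
$D$-closed $n$-forms in $L^2(B)$. So the infimum is attained and
$\|\cdot\|_\tau$ is a Hermitian norm. Restriction and the operator $K$ show that
a change of $B$ changes the norm by a bounded factor. Clearly
$\|a\|_\tau\lesssim|a|$, where $|\cdot|$ is any fixed Hermitian norm on $Q_X$.

\begin{proposition}\label{dual}
One has
$\|a\|_\tau\asymp\tau^{-n}\sup_{b\ne0}|\Res_X(ab)|/\|b\|_\tau$.
\end{proposition}

\begin{proof}
The inequality $\gtrsim$ follows from (\ref{res}) and the Cauchy--Schwarz
inequality. Let $\eta$ be the shortest representative of $a\neq0$. It is
orthogonal to all closed forms of class zero. Define an $n$-form $\eta_1$ by the
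condition that $\int\gamma\wedge\eta_1^\vee$ is the scalar product
$(\gamma,\eta)$ for all $n$-forms $\gamma$. Then $\|\eta_1\|=\|\eta\|$. Taking
$\gamma=D\xi$ with $\xi$ a test form and using (\ref{leib}), we get $D\eta_1=0$.
For $b=[\eta_1]$ one has $\|b\|_\tau\le\|a\|_\tau$ and
$c_n\tau^{-n}\Res_X(ab)=(K\eta,\eta)=\|a\|_\tau^2$.
\end{proof}

For each $\tau$ there is a basis of $Q_X$ which is orthonormal for $|\cdot|$ and
orthogonal for $\|\cdot\|_\tau$. We call its elements the principal axes. Let
$\lambda_1(\tau)\ge\dots\ge\lambda_\mu(\tau)$ be their lengths in the norm
$\|\cdot\|_\tau$.

\begin{definition}
The {\em spectrum} of the vector field $X$ is the list of functions
$\lambda_j=\lambda_j^X$, considered up to the equivalence $\asymp$. The {\em
central Hodge number} $h(X)$ is the number of indices $j$ with
$\lambda_j\asymp\tau^{-n/2}$.
\end{definition}

By the minimax principle the spectrum does not depend on $B$ or on $|\cdot|$.
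Proposition~\ref{dual} gives the symmetry
\begin{equation}\label{sym}
\lambda_j\lambda_{\mu+1-j}\asymp\tau^{-n},\qquad
\lambda_1\cdots\lambda_\mu\asymp\tau^{-n\mu/2}.
\end{equation}
The indices $j$ for which $\tau^{n/2}\lambda_j$ is unbounded form an initial
segment $1\le j\le r(X)$. By (\ref{sym}) one has $r(X)\le\mu/2$ and
\begin{equation}\label{hr}
h(X)=\mu(X)-2r(X).
\end{equation}
We also note the following consequence of (\ref{sym}).
\begin{itemize}
\item[$(*)$] Let $e_1,\dots,e_\mu$ be a $|\cdot|$-orthonormal basis, possibly
depending on $\tau$. If $\|e_j\|_\tau\lesssim m_j(\tau)$ and
$\prod m_j\asymp\tau^{-n\mu/2}$, then
$\|\sum c_je_j\|_\tau\asymp\sum|c_j|m_j$.
\end{itemize}
Indeed, the Gram matrix of the vectors $e_j/m_j$ is bounded and its determinant
is bounded from below.

\begin{proposition}\label{func}
\begin{enumerate}
\item If $I_{X'}\subset I_X$, then the projection $\pi:Q_{X'}\to Q_X$ satisfies
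$\|\pi a\|_\tau\lesssim\|a\|_\tau$. In particular
$\lambda_j^X\lesssim\lambda_j^{X'}$ for $j\le\mu(X)$.
\item Every isomorphism between the local algebras of two vector fields on
$(\CC^n,0)$ preserves the norms up to $\asymp$.
\item For the direct sum of vector fields $X$ and $X'$ in independent variables,
the norm on $Q_X\otimes Q_{X'}$ is equivalent to the tensor product of the norms.
The spectrum consists of the products $\lambda_i^X\lambda_j^{X'}$, arranged in
decreasing order.
\item There is $c>0$ such that $\|ab\|_\tau\lesssim\tau^{-c}|a|\,\|b\|_\tau$ for
$a$ in the maximal ideal of $Q_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $X'_i=\sum M_{ij}X_j$ with $M$ holomorphic. The substitution
$dz_j\mapsto\sum_iM_{ij}dz_i$, $d\bar z_j\mapsto d\bar z_j$ defines an
endomorphism of the algebra of forms. It is bounded in $L^2$, commutes with
$\db$, and sends $\omega$ to $\omega'$. Hence multiplication by $\det M$ maps
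$Q_X$ to $Q_{X'}$ with $\|b\det M\|_\tau\lesssim\|b\|_\tau$. The transformation
law $\Res_X(ab)=\Res_{X'}(ab\det M)$ and Proposition~\ref{dual} give the first
assertion. The second follows from the minimax principle, applied to a fixed
linear section of $\pi$.

(2) An isomorphism lifts to an automorphism $\Phi^*$ of $\cO_{\CC^n,0}$, where
$\Phi$ is a change of coordinates. Pullback by $\Phi$ intertwines the operators
$D$ for $\omega$ and for $\Phi^*\omega$, and distorts $L^2$-norms by a bounded
factor. On classes it is $\Phi^*$ followed by multiplication by the Jacobian
determinant. Multiplication by a holomorphic unit commutes with $D$ and also
distorts norms by a bounded factor. Finally, by (1) the choice of generators of
the ideal does not matter.

(3) The exterior product of representatives of $a$ and $a'$ represents
$a\otimes a'$. So $\|a\otimes a'\|_\tau\lesssim\|a\|_\tau\|a'\|_\tau$. Apply
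$(*)$ to the products of the principal axes.

(4) Let $K^\rho$ be the operator $K$ for the function $\chi(z/\rho)$,
$\rho\le1$. Since $|X|$ is bounded from below by a power of $|z|$, the norm of
$K^\rho$ is $\lesssim1+\tau^{-1}\rho^{-l}$ for some $l$. Take $\rho=\tau^{-1/l}$.
If $\eta$ represents $b$, then $aK^\rho\eta$ represents $ab$ and has norm
$\lesssim\rho|a|\,\|\eta\|$.
\end{proof}

\begin{example}\label{homog}
Let $X=X^0+(\text{terms of degree}>d)$, where the components of $X^0$ are
homogeneous of degree $d$ and have an isolated common zero. A monomial basis
$e_1,\dots,e_\mu$ of $Q_{X^0}$ is a basis of $Q_X$. The degrees $k_j$ of its
elements satisfy $\sum t^{k_j}=(1+t+\dots+t^{d-1})^n$. Substitute
$z=\varepsilon y$ with $\varepsilon=\tau^{-1/(d+1)}$. This preserves $L^2$-norms
of $n$-forms. It transforms $e_j\,dz$ into $\varepsilon^{k_j+n}e_j\,dy$, and
$D_\tau$ into the operator $D_1$ of the field
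$\varepsilon^{-d}X(\varepsilon y)$. This field tends to $X^0$, so its operator
$K_1$ on the unit ball remains bounded. Thus
$\|e_j\|_\tau\lesssim\varepsilon^{k_j+n}$. By $(*)$ the spectrum consists of the
functions
$$\tau^{-(k_j+n)/(d+1)} .$$
Therefore $h(X)$ is the number of points of $\{0,\dots,d-1\}^n$ with the sum of
coordinates $n(d-1)/2$. This is the Petrovskii number.
\end{example}

\begin{remark}
The field $z\,\partial/\partial z$ on $\CC$ has the spectrum $\tau^{-1/2}$. By (2)
and (3), the functions $\tau^{n/2}\lambda_j$ and the number $h(X)$ are therefore
invariants of the abstract algebra $Q_X$, independently of the number of
variables used to present it.
\end{remark}

\section{On the harmonic forms of an isolated critical point}\label{sec2}

Now let $X=\grad f$, where $f(0)=0$, so that $\omega=df$. We write $Q$ for $Q_X$.
By finite determinacy and Proposition~\ref{func}(2) we may assume that
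$f=f_0+\sum z_i^d$, where $f_0$ is a polynomial of degree less than $d$. Then
$|df|\asymp|z|^{d-1}$ at infinity, and $f$ has finitely many critical points. The
ball $B$ contains only one of them and may be taken as small as we please.

On the whole of $\CC^n$ consider
$$D=\db+\tau\,df\wedge,\qquad D'=\partial+\tau\,d\bar f\wedge,\qquad
\Delta=DD^*+D^*D .$$
We use the $L^2$ Hodge theory of these operators for fixed $\tau$ (\cite{KL},
\cite{F}, \cite[\S2]{LW}). It says the following. The operator $\Delta$ has
discrete spectrum. Its kernel consists of Schwartz forms, and its Green operator
$G$ preserves Schwartz forms. The K\"ahler identities hold: $D$ anticommutes with
$D'$ and with $D'^*$, and $\Delta=D'D'^*+D'^*D'$. In particular $G$ commutes with
$D$, $D'$ and their adjoints.

Let $\cH=\cH_\tau$ be the space of harmonic $n$-forms and let $\Pi$ be the
orthogonal projection onto it. The dependence on $\tau$ is controlled by the
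identities
\begin{equation}\label{conj}
D_\tau=\tau^PD_1\tau^{-P},\qquad K_\tau=\tau^PK_1\tau^{-P}.
\end{equation}
The kernel and the (closed) image of $D_\tau$ are obtained from those of $D_1$ by
the invertible operator $\tau^P$. Hence $\Pi$ depends smoothly on $\tau$.
Moreover, the distance from a form $\xi$ to $\ker D_\tau$ is
$\lesssim\tau^n\|D_\tau\xi\|$. Therefore
\begin{equation}\label{gap}
\|G\|\lesssim\tau^{2n}.
\end{equation}

Define $\iota:Q\to\cH$ by $\iota a=\Pi K(a\,dz)$. The restriction of $\iota a$ to
$B$ represents $a$. Conversely, $\iota a=\Pi K\eta$ for every representative
$\eta$ of $a$ on $B$. Thus
$$\|\iota a\|\asymp\|a\|_\tau .$$
Let $\cH_0=\iota(Q)$, and let $\Pi_0$ be the orthogonal projection onto $\cH_0$.
For $\eta\in\cH$ put
$$\zeta=G(\tau\,d\bar f\wedge\eta),\qquad\zeta'=G(\tau\,df\wedge\eta).$$
We call a quantity {\em negligible} if it is $\lesssim e^{-c\tau}$ for some
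$c>0$. The sign $\approx$ denotes equality up to a negligible error; for forms
the error is measured in $L^2$.

\begin{proposition}\label{loc}
The following statements hold uniformly for $\eta\in\cH$ with $\|\eta\|=1$.
\begin{enumerate}
\item $\|e^{|z|}\eta\|\lesssim1$.
\item On any fixed compact set without critical points of $f$, the forms $\eta$,
$\zeta$ and $\zeta'$ are negligible.
\item $\chi\eta\approx\Pi_0\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
One has $\Delta=\Delta_{\db}+\tau^2|df|^2+\tau L$, where $\Delta_{\db}$ is the
flat Laplacian and $L$ is an operator of order zero whose coefficients are linear
in the second derivatives of $f$ and $\bar f$. For a Schwartz form $\xi$ and a
real bounded Lipschitz function $\varphi$, integration by parts gives Agmon's
inequality
$$\int(\tau^2|df|^2-\tau|L|)\varphi^2|\xi|^2\le
\mathrm{const}\int|d\varphi|^2|\xi|^2+\|\varphi\Delta\xi\|\,\|\varphi\xi\| .$$
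Outside a fixed neighbourhood of the critical points,
$\tau^2|df|^2-\tau|L|\gtrsim\tau^2$.

For (1) let $\varphi$ be $\min(e^{|z|},l)$ multiplied by a fixed function which
vanishes near the critical points and equals $1$ near infinity. Take $\xi=\eta$
and let $l\to\infty$.

For (2) let $\Sigma$ be the given set and $\Sigma'$ a compact neighbourhood of it
without critical points. Take $\varphi=e^{c\tau\rho}-1$, where $0\le\rho\le1$,
$\rho=1$ on $\Sigma$ and $\rho=0$ outside $\Sigma'$. Then
$|d\varphi|^2\le2c^2\tau^2|d\rho|^2(\varphi^2+1)$. For small $c$ we obtain
$$\|\xi\|_{L^2(\Sigma)}\lesssim e^{-c\tau}\|\xi\|+\|\Delta\xi\|_{L^2(\Sigma')}.$$
This proves (2) for $\eta$. The forms $\tau\,d\bar f\wedge\eta=D(\tau\bar f\eta)$
and $\tau\,df\wedge\eta=D'(\tau f\eta)$ are orthogonal to the harmonic forms, so
they equal $\Delta\zeta$ and $\Delta\zeta'$. By (1) and (\ref{gap}) the norms of
$\zeta$ and $\zeta'$ are bounded by a power of $\tau$. So the same estimate
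proves (2) for them.

By (2) the forms $D(\chi\eta)$ and $D^*(\chi\eta)$ are negligible, and so is
$K\eta-\chi\eta$. Using (\ref{gap}) we get
$\chi\eta\approx\Pi(\chi\eta)\approx\Pi K\eta\in\cH_0$. If $\|\iota a\|=1$, then
$|a|\lesssim\tau^n$ by (\ref{sym}), and
$$(\eta-\Pi K\eta,\iota a)=(\eta-\Pi K\eta,K(a\,dz))\approx
((1-\chi)\eta,K(a\,dz))\approx0 .$$
Hence $\Pi K\eta\approx\Pi_0\eta$, which proves (3).
\end{proof}

Put $s=\log\tau$ and denote $d/ds$ by a dot. Define operators on $\cH$ by
$$C\eta=\Pi(\tau f\eta),\qquad C^*\eta=\Pi(\tau\bar f\eta),\qquad
R\eta=\Pi P\eta .$$
For $\eta\in\cH$ put $A=D^*\zeta'$ and $A'=D'^*\zeta$. If $\eta\in\cH_\tau$
depends smoothly on $\tau$, then
\begin{align}
\tau f\eta&=C\eta+D'^*\zeta', & \tau\bar f\eta&=C^*\eta+D^*\zeta,\label{dec1}\\
P\eta&=R\eta-A+A', & \dot\eta&=\Pi\dot\eta-A-A'.\label{dec2}
\end{align}
Indeed, $D'^*(f\eta)=0$ and $D^*(\bar f\eta)=0$, so (\ref{dec1}) consists of the
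Hodge decompositions for $D'$ and for $D$. Since
$D'^*(\bar f\eta)=-(df\wedge)^*\eta$, one has
$$A=D^*G(\tau\,df\wedge\eta),\qquad
A'=D'^*DG(\tau\bar f\eta)=DG(\tau(df\wedge)^*\eta).$$
Now (\ref{dec2}) consists of the Hodge decompositions for $D$, because
$$DP\eta=D\dot\eta=-\tau\,df\wedge\eta,\qquad
D^*P\eta=-D^*\dot\eta=\tau(df\wedge)^*\eta .$$
The forms $A$ and $A'$ are orthogonal to each other and to $\cH$. The forms
$\zeta$ and $\zeta'$ are annihilated by both $D$ and $D'$. So the two expressions
for $\Delta$ give $\|A\|=\|D'^*\zeta'\|$ and $\|A'\|=\|D^*\zeta\|$. By
(\ref{dec1}) and the equality $\|f\eta\|=\|\bar f\eta\|$,
\begin{equation}\label{AB}
\|A\|^2-\|A'\|^2=\|C^*\eta\|^2-\|C\eta\|^2 .
\end{equation}

We transfer these relations to the fixed space $Q$. Let $F$ be the operator of
multiplication by $f$ on $Q$. Then $C\iota=\tau\iota F$, since $f$ commutes with
$D$ and $K$. Let $g=g_\tau$ be the Hermitian form $g(a,b)=(\iota a,\iota b)$, and
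let $F^*$ be the $g$-adjoint of $F$. Define $S$ by $\dot g(a,b)=2g(Sa,b)$, and put
$$m(s)=\tau^2\tr(FF^*).$$

If $\eta\in\cH_0$ and $\eta_1\in\cH\cap\cH_0^\perp$ are unit vectors, then
$\chi\eta\approx\eta$ and $\chi\eta_1\approx0$. Therefore
$$(\tau\bar f\eta,\eta_1)=(\eta,\tau f\eta_1)\approx(\chi\eta,\tau f\eta_1)
=(\tau\bar f\eta,\chi\eta_1)\approx0 ,$$
and similarly $(P\eta,\eta_1)\approx0$. In other words,
\begin{equation}\label{inv}
(1-\Pi_0)C^*\Pi_0\approx0,\qquad(1-\Pi_0)R\Pi_0\approx0 .
\end{equation}

\begin{proposition}\label{ode}
One has $\dot S\approx2\tau^2[F,F^*]$ in the operator norm defined by $g$.
Moreover $\int^\infty m(s)\,ds<\infty$.
\end{proposition}

\begin{proof}
Let $\eta=\iota a$ with $a$ fixed. By (\ref{conj}) the form $\tau^{n-P}\eta$ lies
in $K_1(a\,dz)+\im D_1$. Differentiating, we see that
$\dot\eta+(n-P)\eta\in\im D_\tau$. Hence $\Pi\dot\eta=(R-n)\eta$. It follows that
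$\dot g(a,a)=2((P-n)\eta,\eta)$ and $\iota S=\Pi_0(R-n)\iota$. In particular $S$
is $g$-selfadjoint with eigenvalues in $[-n,0]$. By (\ref{dec2}) and (\ref{AB}),
$$\ddot g(a,a)=4\operatorname{Re}((P-n)\eta,\dot\eta)
=4\|(R-n)\eta\|^2+4\|C^*\eta\|^2-4\|C\eta\|^2 .$$
On the other hand, $\ddot g(a,a)=4g(Sa,Sa)+2g(\dot Sa,a)$. By (\ref{inv}), for
$g(a,a)=1$ we get
$$g(\dot Sa,a)\approx2\tau^2\bigl(g(F^*a,F^*a)-g(Fa,Fa)\bigr).$$
This is the first assertion.

The operator $F$ is constant and $dF^*/ds=2[F^*,S]$. Thus
$\dot m=2m+2\tau^2\tr(S[F,F^*])$, and the function $p=m-\frac12\tr S^2$ satisfies
$\dot p\approx2m$. As $m\ge p$, we have $\dot p\ge2p-2$ for large $s$. So
$e^{-2s}(p-1)$ is non-decreasing. By Proposition~\ref{func}(4) one has
$m=o(\tau^2)$, so this function tends to zero. Hence $p\le1$ for large $s$.
Integrating the relation $\dot p\approx2m$ gives the second assertion.
\end{proof}

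It remains to connect harmonic forms with the Gauss--Manin system. For a
holomorphic $n$-form $v$ on $B$ and $u\in\CC$ put
$$\psi_v=\psi_v(u,\tau)=\Pi(\chi e^{-u\tau\bar f}v).$$
This vector depends holomorphically on $u$.

\begin{proposition}\label{per}
There is $\varepsilon>0$ such that, for fixed holomorphic forms $v$ of degree $n$
and $\beta$ of degree $n-1$, one has uniformly for $|u|=\varepsilon$
\begin{gather*}
\psi_v\approx\Pi_0\psi_v,\qquad
\psi_{df\wedge\beta}\approx-\frac u\tau\,\psi_{d\beta},\\
\Pi\dot\psi_v+(u^{-1}C+uC^*)\psi_v\approx\frac\tau u\,\psi_{fv}.
\end{gather*}
Moreover, $\|C\psi_v\|$ and $\|C^*\psi_v\|$ are at most $\sqrt m\,\|\psi_v\|$ plus
a negligible term.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the closure of the set $\{0<\chi<1\}$. Choose $\varepsilon$ so
small that the errors in Proposition~\ref{loc}(2) for $\Sigma$, in
Proposition~\ref{loc}(3), and in (\ref{inv}) remain negligible after
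multiplication by $\exp(\varepsilon\tau\sup_B|f|)$. Put
$\theta=\chi e^{-u\tau\bar f}v$ and $\mathcal D=D+uD'$.

For a unit vector $\eta\in\cH$ orthogonal to $\cH_0$ one has
$(\theta,\eta)=(e^{-u\tau\bar f}v,\chi\eta)\approx0$. This gives the first
relation. Together with (\ref{inv}) and $\|C\|\lesssim\tau$, it gives the last
assertion. The second relation follows by applying $\Pi$ to the identity
$$\mathcal D(\chi e^{-u\tau\bar f}\beta)=e^{-u\tau\bar f}
\bigl(\chi(u\,d\beta+\tau\,df\wedge\beta)+(\db\chi+u\,\partial\chi)\wedge\beta
\bigr),$$
since $\Pi\mathcal D=0$ and the last term is supported in $\Sigma$.

The form $\mathcal D\theta=e^{-u\tau\bar f}\db\chi\wedge v$ is also supported in
$\Sigma$. So for a unit vector $\eta\in\cH$ one has
$(\mathcal D\theta,\zeta)\approx0$ and $(\mathcal D\theta,\zeta')\approx0$. By
(\ref{dec1}) these relations read
$$u(\theta,A')\approx(C\psi_v-\tau f\theta,\eta),\qquad
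(\theta,A)\approx u(C^*\psi_v-\tau\bar f\theta,\eta).$$
Extend $\eta$ to a smooth family of harmonic forms with $\Pi\dot\eta=0$. Then
(\ref{dec2}) gives
$$(\dot\psi_v,\eta)=\frac d{ds}(\theta,\eta)
=-(u\tau\bar f\theta,\eta)-(\theta,A)-(\theta,A').$$
The terms with $\bar f\theta$ cancel, and the third relation follows.
\end{proof}

\section{The index of a vector field and the mixed Hodge structure}\label{sec3}

We recall the facts about the mixed Hodge structure of an isolated critical point
which we need. The spectral numbers $\alpha_1,\dots,\alpha_\mu$ of $f$ are
normalised to lie in $(0,n)$. They are symmetric about $n/2$. They are the jumps
of the $V$-filtration on $Q\cong\Omega^n_0/df\wedge\Omega^{n-1}_0$, and
$FV^\alpha\subset V^{\alpha+1}$. The space $\mathrm{gr}_VQ$ is isomorphic to the
graded space of the Hodge filtration on the vanishing cohomology. Under this
isomorphism the operator $N=\mathrm{gr}\,F$ of degree $1$ corresponds, up to a
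non-zero factor, to the logarithm of the unipotent part of the monodromy
(\cite{V1}, \cite{SS}).

Choose a homogeneous Jordan basis of $N$. To the elements
$e,Ne,\dots,N^le$ of a Jordan chain assign the weights $l,l-2,\dots,-l$. The
degrees and the weights $(\alpha_j,w_j)$ of the basis elements are the {\em
spectral pairs} of $f$, with the weights centred at zero. They carry the same
information as the Hodge numbers $h^{p,q}_\lambda$ of \cite{St}. We number them so
that the pairs $(\alpha_j,-w_j)$ increase lexicographically. The multiplicity of
the pair $(n/2,0)$ is
$$h(f)=\begin{cases}h^{k,k}_1&\text{for }n=2k,\\
h^{k,k}_{-1}&\text{for }n=2k+1.\end{cases}$$

\begin{theorem}\label{theo1}
\begin{enumerate}
\item Let $X$ be a germ of a real analytic vector field on $(\RR^n,0)$ whose
complexification has an isolated zero. Then
$$|\ind_0X|\le h(X),\qquad\ind_0X\equiv h(X)\pmod 2 .$$
\item If $f:(\CC^n,0)\to(\CC,0)$ has an isolated critical point, then the
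spectrum of $\grad f$ is
$$\lambda_j\asymp\tau^{-\alpha_j}(\log\tau)^{w_j/2},\qquad j=1,\dots,\mu .$$
In particular $h(\grad f)=h(f)$.
\end{enumerate}
\end{theorem}

Thus (1) is Arnold's inequality for gradient fields and, by Example~\ref{homog},
the Petrovskii--Oleinik inequality for homogeneous fields. Combining the theorem
with Proposition~\ref{func}(1) and (\ref{hr}), we can compare an arbitrary field
with gradient ones. Let $J_f$ denote the Jacobian ideal of $f$; the function $f$
need not be real.

\begin{corollary}
If $J_f\subset I_X$, then
$\lambda^X_j\lesssim\tau^{-\alpha_j}(\log\tau)^{w_j/2}$ for $j\le\mu(X)$. If
$I_X\subset J_f$, then the opposite inequalities hold for $j\le\mu(f)$, and for
real $X$
$$|\ind_0X|\le h(X)\le\mu(X)-\mu(f)+h(f).$$
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{theo1}]
Let $X$ be real and let $\mathrm c(z)=\bar z$. The antilinear isometry
$\eta\mapsto\overline{\mathrm c^*\eta}$ commutes with $D$ and induces the complex
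conjugation on $Q_X$. Hence $\|\cdot\|_\tau$ is invariant under conjugation.
Choose $|\cdot|$ invariant as well. Then the principal axes can be taken real.

Put $r=r(X)$ and suppose that $r>0$. By (\ref{sym}) there is a sequence
$\tau\to\infty$ along which $\tau^{n/2}\lambda_{\mu-r+1}\to0$. Along a subsequence
the last $r$ principal axes converge to $r$ orthonormal real vectors. By
Proposition~\ref{dual},
$$|\Res_X(ab)|\lesssim\tau^n\|a\|_\tau\|b\|_\tau .$$
So the limit vectors span a totally isotropic subspace of the real residue form.
This form is non-degenerate, and its signature is $\ind_0X$ (\cite{EL},
\cite{Kh}). Thus $|\ind_0X|\le\mu-2r=h(X)$. For $r=0$ this inequality is trivial.
Both sides have the parity of $\mu$. This proves (1).

Part (2) is a consequence of the following description of the norms themselves.
\end{proof}

\begin{theorem}\label{theo2}
Let $e_j\in V^{\alpha_j}Q$ be lifts of the elements of a homogeneous Jordan basis
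of $N$. Then
$$\Bigl\|\sum c_je_j\Bigr\|_\tau\asymp
\sum|c_j|\,\tau^{-\alpha_j}(\log\tau)^{w_j/2}.$$
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{sec2}. First we prove the rough estimate
\begin{equation}\label{rough}
\|a\|_\tau\le\tau^{-\alpha}e^{O(\sqrt s)}\qquad\text{for fixed }a\in V^\alpha Q.
\end{equation}
By a theorem of M.~Saito (\cite[\S3]{Sa}; see also \cite[\S6]{Sch}), the Brieskorn
lattice $\Omega^n_0/df\wedge d\Omega^{n-2}_0$ contains elements
$v_1,\dots,v_\mu$ with the following properties. The classes of the $v_i$ with
$\alpha_i\ge\alpha$ form a basis of $V^\alpha Q$ for every $\alpha$, and
$$fv_i=\sum_ja_{ij}v_j+\alpha_i\,\partial_t^{-1}v_i$$
with constant coefficients $a_{ij}$. Here
$\partial_t^{-1}(d\beta)=df\wedge\beta$. Since $FV^\alpha\subset V^{\alpha+1}$,
one has $a_{ij}=0$ unless $\alpha_j\ge\alpha_i+1$. Represent the $v_i$ by
holomorphic forms. As $\alpha_i\ne0$, we can choose primitives $\beta_i$ so that
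$$d\beta_i=v_i,\qquad fv_i=\sum_ja_{ij}v_j+\alpha_i\,df\wedge\beta_i$$
are equalities of forms. We take $B$ so small that all these forms are defined on
it.

Put $\psi_i=\psi_{v_i}$. For $|u|=\varepsilon$, Proposition~\ref{per} gives
$$\Pi\dot\psi_i\approx-\alpha_i\psi_i-(u^{-1}C+uC^*)\psi_i
+\frac\tau u\sum_ja_{ij}\psi_j .$$
Hence the locally Lipschitz functions $y_i=\tau^{\alpha_i}\|\psi_i\|$ satisfy
almost everywhere
$$\dot y_i\lesssim\sqrt m\,y_i+\sum_{\alpha_j\ge\alpha_i+1}y_j+1 .$$
By Proposition~\ref{ode} and the Cauchy--Schwarz inequality,
$\int^s\sqrt m=O(\sqrt s)$. Gronwall's inequality and descending induction on
$\alpha_i$ give $y_i\le e^{O(\sqrt s)}$, uniformly for $|u|=\varepsilon$. By the
maximum principle the same bound holds at $u=0$. There
$\psi_i=\Pi(\chi v_i)\approx\Pi Kv_i=\iota[v_i]$. This proves (\ref{rough}).

Next we construct a model $g_0$ of the form $g$. We declare the vectors $e_j$ to
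be $g_0$-orthogonal. Let $e^{(0)},\dots,e^{(l)}$ be those among them which lift
one Jordan chain, with the degrees $\alpha,\dots,\alpha+l$. Put
$$g_0(e^{(k)},e^{(k)})=b_1\cdots b_k\,\tau^{-2(\alpha+k)}s^{l-2k},\qquad
b_k=\frac{k(l-k+1)}4 .$$
We have to prove that $g\asymp g_0$. Denote the $g_0$-adjoint by $\dagger$, and
define $S_0$ by $\dot g_0(a,b)=2g_0(S_0a,b)$. Regard $N$ as an operator on $Q$ by
means of the basis $e_j$. Then $e^{(k)}$ is an eigenvector of $S_0$ with the
eigenvalue $-(\alpha+k)+(l-2k)/(2s)$, and
$$2\tau^2[N,N^\dagger]e^{(k)}=\frac{2(b_k-b_{k+1})}{s^2}\,e^{(k)}
=-\frac{l-2k}{2s^2}\,e^{(k)}=\dot S_0e^{(k)} .$$
The $g_0$-norm of $\tau N$ is bounded. The operator $F-N$ raises degrees by more
than $1$, so the $g_0$-norm of $\tau(F-N)$ is $O(e^{-\delta s})$ for some
$\delta>0$. Together with Proposition~\ref{ode} this gives
\begin{equation}\label{two}
\dot S=2\tau^2[F,F^*]+O(e^{-\delta s}),\qquad
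\dot S_0=2\tau^2[F,F^\dagger]+O(e^{-\delta s}),
\end{equation}
where the errors are measured by $g$ and by $g_0$ respectively.

Write $g(a,b)=g_0(Ea,b)$. The operator $E$ is positive and selfadjoint for both
forms, and $F^*=E^{-1}F^\dagger E$. By (\ref{rough}),
\begin{equation}\label{sub}
\log\tr E\le O(\sqrt s).
\end{equation}
Put $U=S-S_0$. Then $\dot E=2(ES-S_0E)=2U^\dagger E$. Therefore
$$\frac d{ds}\tr E=2\tr(EU),\qquad
\frac{d^2}{ds^2}\tr E=4\tr(U^\dagger EU)+2\tr(E\dot U).$$
The Cauchy--Schwarz inequality $|\tr(EU)|^2\le\tr E\cdot\tr(U^\dagger EU)$ yields
$$\frac{d^2}{ds^2}\log\tr E\ge\frac{2\tr(E\dot U)}{\tr E}.$$
In a $g_0$-orthonormal basis of eigenvectors of $E$, with eigenvalues $E_i$, one
computes
$$\tr\bigl(E([F,F^*]-[F,F^\dagger])\bigr)
=\sum_{i,j}|F_{ij}|^2\,\frac{(E_i-E_j)^2}{E_j}\ge0 .$$
Each error term in (\ref{two}) contributes $O(e^{-\delta s})\tr E$ to
$\tr(E\dot U)$. Thus, for a suitable constant $c>0$, the function
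$\log\tr E+ce^{-\delta s}$ is convex for large $s$. By (\ref{sub}) it must be
non-increasing. Hence $\tr E$ is bounded.

Finally, $\sum\alpha_j=n\mu/2$ and $\sum w_j=0$. So (\ref{sym}) shows that
$\det E\asymp1$. Therefore all eigenvalues of $E$ are bounded from above and from
below, that is, $g\asymp g_0$.
\end{proof}

\begin{remark}
The spectrum and the inequality of Theorem~\ref{theo1}(1) exist for every field.
We have shown that the $\lambda_j$ have the form $\tau^{-\alpha}(\log\tau)^{w/2}$,
with $\alpha$ rational and $w$ an integer, when $Q_X$ is a Milnor algebra, an
algebra from Example~\ref{homog}, or a tensor product of such algebras. We have
not proved that they have this form for every field. It would be interesting to
decide this and to find an algebraic description of the exponents.
\end{remark}

\begin{remark}
The differential equation in Proposition~\ref{ode} is a localised form of the
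$tt^*$ equation of Cecotti and Vafa \cite{CV}, studied analytically in \cite{F}.
The relation between the large scale limit of $tt^*$ geometry and mixed Hodge
structures was established, in the language of twistor structures, in \cite{H},
\cite{HS}, \cite{Sab} and \cite{M}. These are the results closest to
Theorem~\ref{theo2}. The shape of the estimate goes back to Schmid \cite{Sd}, and
the comparison with a model metric by convexity is Simpson's method \cite{Si}. In
all these works the metric is tied to a flat connection, which a non-gradient
field does not provide. The point of the present paper is that the metric is, up
to a bounded factor, a local quotient norm. Its definition and its self-duality
need neither a connection nor a potential.
\end{remark}

\begin{thebibliography}{Kho}

\bibitem[A]{A} V.~I.~Arnold, {\em Index of a singular point of a vector field, the
Petrovskii--Oleinik inequality, and mixed Hodge structures}, Funct. Anal. Appl.
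{\bf 12} (1978), 1--12.

\bibitem[CV]{CV} S.~Cecotti and C.~Vafa, {\em Topological--anti-topological
fusion}, Nuclear Phys. B {\bf 367} (1991), 359--461.

\bibitem[EG]{EG} W.~Ebeling and S.~M.~Gusein-Zade, {\em On the index of a vector
field at an isolated singularity}, arXiv:alg-geom/9710008.

\bibitem[EL]{EL} D.~Eisenbud and H.~Levine, {\em An algebraic formula for the
degree of a $C^\infty$ map germ}, Ann. of Math. {\bf 106} (1977), 19--44.

\bibitem[F]{F} H.~Fan, {\em Schr\"odinger equations, deformation theory and
$tt^*$-geometry}, arXiv:1107.1290.

\bibitem[GH]{GH} P.~Griffiths and J.~Harris, {\em Principles of algebraic
geometry}, Wiley, New York, 1978.

\bibitem[GZ]{GZ} S.~M.~Gusein-Zade, {\em Index of a singular point of a gradient
vector field}, Funct. Anal. Appl. {\bf 18} (1984), 6--10.

\bibitem[H]{H} C.~Hertling, {\em $tt^*$ geometry, Frobenius manifolds, their
connections, and the construction for singularities}, J. Reine Angew. Math.
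{\bf 555} (2003), 77--161.

\bibitem[HS]{HS} C.~Hertling and C.~Sevenheck, {\em Nilpotent orbits of a
generalization of Hodge structures}, J. Reine Angew. Math. {\bf 609} (2007),
23--80.

\bibitem[Kh]{Kh} G.~M.~Khimshiashvili, {\em On the local degree of a smooth map},
Soobshch. Akad. Nauk Gruz. SSR {\bf 85} (1977), 309--312.

\bibitem[Kho]{Kho} A.~G.~Khovanskii, {\em Index of a polynomial vector field},
Funct. Anal. Appl. {\bf 13} (1979), 38--45.

\bibitem[KL]{KL} S.~Klimek and A.~Lesniewski, {\em Local rings of singularities
and $N=2$ supersymmetric quantum mechanics}, Comm. Math. Phys. {\bf 136} (1991),
327--344.

\bibitem[LW]{LW} S.~Li and H.~Wen, {\em On the $L^2$-Hodge theory of
Landau--Ginzburg models}, arXiv:1903.02713.

\bibitem[M]{M} T.~Mochizuki, {\em Asymptotic behavior of variation of pure
polarized TERP structure}, Publ. Res. Inst. Math. Sci. {\bf 47} (2011), 419--534.

\bibitem[Sab]{Sab} C.~Sabbah, {\em Fourier--Laplace transform of a variation of
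polarized complex Hodge structure, II}, Adv. Stud. Pure Math. {\bf 59} (2010),
289--347.

\bibitem[Sa]{Sa} M.~Saito, {\em On the structure of Brieskorn lattice}, Ann. Inst.
Fourier {\bf 39} (1989), 27--72.

\bibitem[SS]{SS} J.~Scherk and J.~H.~M.~Steenbrink, {\em On the mixed Hodge
structure on the cohomology of the Milnor fibre}, Math. Ann. {\bf 271} (1985),
641--665.

\bibitem[Sd]{Sd} W.~Schmid, {\em Variation of Hodge structure: the singularities
of the period mapping}, Invent. Math. {\bf 22} (1973), 211--319.

\bibitem[Sch]{Sch} M.~Schulze, {\em The differential structure of the Brieskorn
lattice}, arXiv:math/0306107.

\bibitem[Si]{Si} C.~Simpson, {\em Harmonic bundles on noncompact curves}, J. Amer.
Math. Soc. {\bf 3} (1990), 713--770.

\bibitem[St]{St} J.~H.~M.~Steenbrink, {\em Mixed Hodge structure on the vanishing
cohomology}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff,
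1977, 525--563.

\bibitem[V1]{V1} A.~N.~Varchenko, {\em On the monodromy operator in vanishing
cohomology and the operator of multiplication by $f$ in the local ring}, Soviet
Math. Dokl. {\bf 24} (1981), 248--252.

\bibitem[V2]{V2} A.~N.~Varchenko, {\em On the local residue and the intersection
form on the vanishing cohomology}, Math. USSR-Izv. {\bf 26} (1986), 31--52.

\end{thebibliography}

\end{document}
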